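\documentclass{amsart}

\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\br}{\overline}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inter}{int}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\begin{document}
\title{Removability of Cantor sets of hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq 4$ we construct a Cantor set of nested flat spheres in $\Sp^n$ that is non-removable for quasiconformal maps, although each of its compact subsets that does not separate $\Sp^n$ is removable. Thus, in these dimensions, a homeomorphic copy of the product of a Cantor set with an $(n-1)$-cube can be removable, a non-removable set need not contain a totally disconnected non-removable set, and removability is not local. This gives negative answers to the higher-dimensional forms of a conjecture of Ntalampekos and of a question of Bishop.
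\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the role of topology in quasiconformal removability. We call a compact set $E\subset\Sp^n$ \textit{removable} if each homeomorphism of $\Sp^n$ that is quasiconformal in $\Sp^n\setminus E$ is quasiconformal in $\Sp^n$. Sets of $\sigma$-finite $(n-1)$-measure are removable \cite[Theorem 35.1]{Va}, and further sufficient conditions appear in \cite{JS}. The basic non-removable set is $C_0\times[0,1]^{n-1}$, where $C_0$ is the middle-thirds Cantor set. Totally disconnected examples were given by Wu \cite{Wu} in the plane and by Bishop \cite{Bi98} in $\R^3$, among others.

Some sets are non-removable however they are embedded. Ntalampekos \cite{Nt21} proved this for Sierpi\'nski carpets, and Ntalampekos and Wu \cite{NW} proved it for $(n-1)$-dimensional Sierpi\'nski spaces in $\Sp^n$. These spaces contain Cantor sets of hypersurfaces, and one may ask whether a small piece of such a family already causes non-removability. This is the first of three related problems.

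\begin{question}\label{q:main}
Let $n\geq2$.
\begin{enumerate}[(a)]
\item Is every compact set in $\Sp^n$ that contains a homeomorphic copy of $C_0\times[0,1]^{n-1}$ non-removable?
\item Does every non-removable compact set in $\Sp^n$ contain a totally disconnected non-removable compact set?
\item If $E\subset \Sp^n$ is removable, $U$ is open, and an embedding $f\colon U\to\Sp^n$ is quasiconformal in $U\setminus E$, must $f$ be quasiconformal in $U$?
\end{enumerate}
\end{question}

All three were posed in the plane: (a) is \cite[Conjecture 1.1]{Nt21}, (b) is Bishop's \cite[Question 4]{Bi26}, and (c) is \cite[Question 2]{Nt19}. Relying on results announced by OpenAI \cite{OA}, Ntalampekos \cite{Nt26} has recently shown that a planar compact set is removable precisely when it is removable for continuous $W^{1,2}$ functions. He deduces affirmative answers to (b) and (c) for $n=2$, and one can derive (a) from the same equivalence. He also proves the analog of (b) for continuous $W^{1,n}$ functions in every dimension. We know of no published answer to any part of Question \ref{q:main} for $n\geq3$.

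We show that all three answers are negative for $n\geq4$, by means of a single example. Let $S$ be the unit sphere of $\R^n$. For $A\subset(0,\infty)$ and $D\subset S$ write $AD=\{ty:t\in A,\ y\in D\}$.

\begin{theorem}\label{thm:main}
Let $n\geq4$ and $K>1$. There exist a Cantor set $C\subset(0,\infty)$ and a homeomorphism $h$ of $\Sp^n$ such that $X=h(CS)$ has measure zero and the following hold.
\begin{enumerate}[\upshape(1)]
\item Some homeomorphism of $\Sp^n$ is $K$-quasiconformal in $\Sp^n\setminus X$ and is not quasiconformal in $\Sp^n$.
\item Every compact set $E\subset X$ that contains none of the spheres $h(tS)$, $t\in C$, is removable. In particular, this applies whenever $\Sp^n\setminus E$ is connected.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
Let $n\geq 4$.
\begin{enumerate}[\upshape(a)]
\item Some homeomorphism of $\Sp^n$ maps $C_0\times[0,1]^{n-1}$ onto a removable set.
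\item There is a non-removable compact set in $\Sp^n$ all of whose totally disconnected compact subsets are removable.
\item There are a removable set $E$, an open set $U$, and an embedding of $U$ into $\Sp^n$ that is quasiconformal in $U\setminus E$ but not in $U$.
\end{enumerate}
\end{corollary}

The proof of (1) uses the idea of \cite{NW}, which builds on the subdivision method of Whyburn and Cannon. One shrinks a complementary component by a similarity. The room that this frees is subdivided again and again, and further complementary components are placed in it, in such a way that the maps and their inverses converge. In \cite{NW} the components are small, so similarities suffice throughout. Ours are thin shells of large diameter. We move them by similarities in a round model and repair the distortion with the corrugations of Nash \cite{Na} and Kuiper \cite{Ku}. Flexible surfaces play a comparable role in \cite{Bi98}.

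This scheme takes no notice of the shape of the spheres, so between two subdivisions we may crumple them as we wish. We use this freedom to prove (2). We cover each sphere with many small buttons, which belong to one side and are enclosed by the other. Shrinking the whole inside of the sphere undoes all buttons at once. But if a map is quasiconformal across some open piece of the sphere, then tethers running from that piece keep every button fastened.

The buttons require $2$-dimensional sets to be negligible, which is why $n\geq4$. Our argument does not settle the following.

\begin{question}
What are the answers to Question \ref{q:main} for $n=3$? For $n\geq 3$, is every homeomorphic copy of $C_0\times \Sp^{n-1}$ in $\Sp^n$ non-removable?
\end{question}

Section \ref{sec:main} derives Theorem \ref{thm:main} and Corollary \ref{cor:main} from Lemma \ref{lem:lock}, which is proved in Section \ref{sec:lock}. The analytic facts that we need are collected in Section \ref{sec:facts}.

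\section{Proof of main result}\label{sec:main}

We identify $\Sp^n$ with $\R^n\cup\{\infty\}$ and put $B_t=B(0,t)$. An embedding $u$ of an open set is \textit{$K$-quasiconformal} if $u\in W^{1,n}_{\mathrm{loc}}$ and $|Du|^n\leq KJ_u$ almost everywhere. It is \textit{normalized} if it fixes $\infty$ and two points of $\R^n\setminus \br{B_4}$, chosen once and for all. Diffeomorphisms are smooth and preserve orientation. A positive number $\lambda$ also denotes the dilation $x\mapsto\lambda x$. A \textit{smooth cube} is the image of $[0,1]^{n-1}$ under a smooth embedding of a neighborhood of it.

\begin{definition}
An open set $N\subset B_3$ is \textit{$(K,\varepsilon)$-negligible} if $|N|<\varepsilon$ and the following holds. For each normalized homeomorphism $f$ of $\Sp^n$ that is $K$-quasiconformal outside a compact subset of $N$, there is a normalized $K$-quasiconformal homeomorphism $F$ of $\Sp^n$ with $\int_{B_4}|f-F|<\varepsilon$.
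\end{definition}

Part (2) of the theorem rests on the next lemma.

\begin{lemma}\label{lem:lock}
Let $n\geq4$, $K\geq1$, $\varepsilon>0$, and let $\Delta\subset B_3$ be a finite union of pairwise disjoint smooth cubes. There is a diffeomorphism $\theta$ of $\R^n$, supported in the $\varepsilon$-neighborhood of $\Delta$ and moving points by less than $\varepsilon$, such that $\theta(\Delta)$ lies in a $(K,\varepsilon)$-negligible open set.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $\lambda\in(0,1)$ so small that
\begin{equation}\label{eq:lambda}
\bigl(\log(6/\lambda)\bigr)^{n-1}>K(\log 6)^{n-1}.
\end{equation}
Fix smooth cubes $D_1,D_2,\ldots\subset S$ such that each proper closed subset of $S$ lies in the relative interior of one of them. Large cubes in countably many stereographic charts will do.

A \textit{configuration} consists of radii $1=r_1<\dots<r_m<2$, factors $\lambda=\lambda_0<\dots<\lambda_m=1$, and diffeomorphisms $h$ and $\Psi$ of $\R^n$, compactly supported in $\{1/2<|x|<3\}$ and $\{\lambda/2<|x|<3\}$ respectively. The radii determine the \textit{gaps}
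\[
G_0=\{|x|\leq r_1\},\qquad G_j=\{r_j\leq|x|\leq r_{j+1}\},\qquad G_m=\{|x|\geq r_m\}.
\]
We require that, for $0\leq j\leq m$,
\begin{equation}\label{eq:config}
g_j\coloneqq\Psi\circ\lambda_j\circ h^{-1}\ \text{ is $K$-quasiconformal in a neighborhood of } h(G_j).
\end{equation}
The sets $\lambda_jG_j$ are pairwise disjoint, and are separated by the open shells $W_j=\{\lambda_{j-1}r_j<|x|<\lambda_jr_j\}$, $1\leq j\leq m$. We start with $m=1$ and $h=\Psi=\mathrm{id}$, and we use two operations.

\smallskip
\textit{Subdivision.} For $1\leq j\leq m$ let $\mu_j=(\lambda_{j-1}+\lambda_j)/2$. Apply Proposition \ref{prop:corr} to the diffeomorphism $\Psi\circ\mu_j\circ h^{-1}$ and the sphere $h(r_jS)$. This allows us to change $\Psi$ arbitrarily little, on a compact subset of $W_j$, so that $\Psi\circ\mu_j\circ h^{-1}$ becomes $K$-quasiconformal near $h(r_jS)$. Add a radius $r_j'$ slightly larger than $r_j$, and give the new gap $\{r_j\leq|x|\leq r_j'\}$ the factor $\mu_j$. If $r_j'-r_j$ is small, then \eqref{eq:config} holds for the new gap. It persists for what remains of the old gaps, which keep their factors. We call $r_j$ and $r_j'$ descendants of $r_j$.

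\smallskip
\textit{Locking.} Let $K'\geq1$ and indices $i(1),\dots,i(m)$ be given. Choose pairwise disjoint thin open shells $T_j$ around $r_jS$, and put $T_0=T_{m+1}=\emptyset$. If the shells are thin enough, then:
\begin{itemize}
\item $g_j$ is $K$-quasiconformal on $h(G_j')$, where $G_j'=T_j\cup G_j\cup T_{j+1}$;
\item the sets $\lambda_jG_j'$ are pairwise disjoint.
\end{itemize}
Apply Lemma \ref{lem:lock}, with $K'$ and a small $\varepsilon$, to $\Delta=\bigcup_jh(r_jD_{i(j)})$. We obtain a diffeomorphism $\theta$ and a $(K',\varepsilon)$-negligible set $N\supset\theta(\Delta)$. For small $\varepsilon$, the diffeomorphism $\vartheta=h^{-1}\circ\theta\circ h$ is supported in $\bigcup_j T_j$, and it preserves each $G_j'$. Replace $h$ by $h\circ\vartheta=\theta\circ h$. Replace $\Psi$ by $\Psi\circ\lambda_j\circ\vartheta\circ\lambda_j^{-1}$ on each $\lambda_jG_j'$, and keep it elsewhere. Neither $h(G_j')$ nor the restriction of $g_j$ to this set changes, so \eqref{eq:config} persists.

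\smallskip
Round $k$ of the construction consists of one subdivision, followed by one locking with $\varepsilon\leq1/k$ for each integer $K'\leq k$ and each choice of $i(1),\dots,i(m)\leq k$. In every operation we can make the changes in $h^{\pm1}$ and $\Psi^{\pm1}$, the numbers $r_j'-r_j$, and the widths of the $T_j$ as small as we wish. Choosing them successively, we arrange the following.
\begin{enumerate}[(i)]
\item The maps $h^{\pm1}$ and $\Psi^{\pm1}$ converge uniformly, and the widths of the shells $T_j$ tend to zero. From now on $h$ and $\Psi$ denote the limit homeomorphisms.
\item If $r_1,\dots,r_m$ are the radii at the end of round $k$, then all later descendants of $r_j$ lie in a closed interval $I_j\ni r_j$ of length at most $1/k$. These intervals are pairwise disjoint.
\item For each locking of round $k$, the limit $h$ maps $\bigcup_jI_jD_{i(j)}$ into the corresponding set $N$.
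\end{enumerate}
Condition (iii) can be met because $N$ is open and contains the compact set $\theta(\Delta)$. The closure $C$ of the set of all radii is a Cantor set. Put $X=h(CS)$. Two of the cubes $D_i$ cover $S$, so $|X|=0$ by (iii).

\smallskip
We prove (1). The factors are dense in $[\lambda,1]$. Hence they extend to a continuous nondecreasing function $\Lambda$ on $[0,\infty)$ that is constant on each component of the complement of $C$. The map $f_0(x)=\Lambda(|x|)x$ is a homeomorphism, and it is a similarity on each component of $\R^n\setminus CS$. Set
\[
f=\Psi\circ f_0\circ h^{-1}.
\]
Let $V$ be a closed ball in $\R^n\setminus CS$, and let $\mu$ be the value of $\Lambda$ there. From some round on, $V$ lies in the gap with factor $\mu$ and misses all the shells $T_j$. The operations then change neither the first diffeomorphism of the configuration on $V$ nor the second on $\mu V$. By \eqref{eq:config}, $f$ is $K$-quasiconformal in the interior of $h(V)$. Thus $f$ is $K$-quasiconformal outside $X$.

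If $f$ were quasiconformal, it would be $K$-quasiconformal, since $|X|=0$. But $f(x)=\lambda x$ for $|x|\leq1/2$ and $f(x)=x$ for $|x|\geq3$. Comparing the moduli of the curve families that cross the rings $\{1/2<|x|<3\}$ and $\{\lambda/2<|x|<3\}$, we contradict \eqref{eq:lambda}.

\smallskip
We prove (2). For each $t\in C$ the set $E_t=\{y\in S:h(ty)\in E\}$ is a proper closed subset of $S$, so it lies in the interior of some $D_i$. As $E$ is compact, $E_{t'}\subset D_i$ for all $t'\in C$ near $t$. By the compactness of $C$ and (ii), in each sufficiently late round $k$ there are indices $i(j)\leq k$ with $E\subset h(\bigcup_jI_jD_{i(j)})$. By (iii), $E$ lies in a $(K',1/k)$-negligible set for every integer $K'\leq k$.

Let $g$ be a homeomorphism of $\Sp^n$ that is $K'$-quasiconformal outside $E$, with $K'$ an integer. After composing with a M\"obius map, we may assume that $g$ is normalized. Then $g$ is a limit in $L^1(B_4)$ of normalized $K'$-quasiconformal homeomorphisms. By Theorem \ref{thm:compact}, $g$ agrees in $B_4$ with such a homeomorphism. Since $E\subset B_3$, the map $g$ is quasiconformal in $\Sp^n$.
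\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Any two Cantor sets in $\R$ correspond under an increasing homeomorphism of $\R$. Also, any two smooth embeddings of an $n$-cube in $\R^n$ differ by a homeomorphism of $\Sp^n$. Hence some homeomorphism of $\Sp^n$ maps $C_0\times[0,1]^{n-1}$ onto $h(CD_1)$, which is removable by Theorem \ref{thm:main}(2). This proves (a), and $X$ itself is an example for (b).

For (c), take two of the cubes, say $D$ and $D'$, whose interiors cover $S$. The open sets
\[
U=\Sp^n\setminus h\bigl(C(S\setminus\inter D)\bigr),\qquad U'=\Sp^n\setminus h\bigl(C(S\setminus\inter D')\bigr)
\]
cover $\Sp^n$. So the map $f$ from Theorem \ref{thm:main}(1) fails to be quasiconformal in one of them, say $U$. The set $E=h(CD)$ is removable and contains $U\cap X$, so $f$ is quasiconformal in $U\setminus E$.
\end{proof}

\section{Proof of Lemma \ref{lem:lock}}\label{sec:lock}

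Put $d=n-1$ and $I=[0,1]^d$, and write points of $\R^n$ as $(y,t)\in\R^d\times\R$. Each cube of $\Delta$ is $\varphi(I\times\{0\})$, where $\varphi$ is a smooth bi-Lipschitz embedding of a neighborhood of $I\times\{0\}$ into $B_3$. We take these charts to have disjoint images, and we carry out the construction in all of them at once. We identify sets in a chart with their images under $\varphi$, and a map $u$ with $u\circ\varphi$. This changes dilatations only by a fixed factor. In this section $C$ and $c$ denote positive constants that depend only on $n$, $K$ and the charts, unless further dependence is shown.

Let $u$ be a normalized $K$-quasiconformal embedding of the complement of a compact set $Y\subset B_3$. By Theorem \ref{thm:compact}, the image of $\Sp^n\setminus\br{B_4}$ contains a fixed neighborhood of $\infty$. Since $u$ is injective and $|Du|^n\leq KJ_u$,
\begin{equation}\label{eq:bound}
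|u|\leq C\ \text{ on }B_4\setminus Y,\qquad\int_{B_4\setminus Y}|Du|^n\leq C.
\end{equation}
If $u$ extends to a homeomorphism of $\Sp^n$, then the first bound holds on all of $B_4$.

We now describe the buttons. Fix a small $r>0$ with $1/(8r)$ an integer. Divide $I$ into cubes $Q$ of side $8r$, let $v$ denote the center of $Q$, and put $I'=[-r,1+r]^d$. Choose pairwise disjoint smooth arcs $\gamma_v\subset(-2r,1+2r)^d$ with these properties:
\begin{itemize}
\item $\gamma_v$ starts at $v$, is straight until it leaves $\br B(v,3r)$, and does not return to this ball;
\item $\gamma_v$ misses the balls $\br B(v',3r)$ about the other centers;
\item $\gamma_v$ ends with a straight piece at a point $p_v\notin I'$.
\end{itemize}
Fix $\rho\in(0,r)$ smaller than the tubular radius of each arc, and so small that the sets
\[
A_v'=\br B(v,2r)\cup\{y:\dist(y,\gamma_v)\leq\rho\}
\]
are pairwise disjoint closed topological balls. For parameters $0<\sigma<\rho/4$ and $0<s<r/100$, let
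\[
A_v=\br B(v,r)\cup\{y:\dist(y,\gamma_v)\leq\sigma\}.
\]
Let $c_v$ be the union of the balls $\br B(a,s/4)$ with $a\in s\Z^d$ and $B(a,s/2)\subset B(v,r/2)$. Note that $|c_v|\geq cr^d$. Define
\[
P=\{t\leq0\}\cup\bigcup_v\bigl(c_v\times[0,2r]\bigr)\cup\bigcup_v\bigl(A_v\times[2r,3r]\bigr),
\qquad Y=Y(\sigma,s)=\partial P\cap(I'\times\R).
\]
The \textit{head} $O_v=B(v,r)\times(2r,3r)$ is joined to the lower half-space by the \textit{channels} $c_v\times[0,2r]$. It is also joined to the region beyond $I'$, where $Y$ is absent, by a thin \textit{tether} along $\gamma_v$. The complement of $Y$ is connected.

The set $Y$ is not a cube, but it can be approximated by cubes once we add a $2$-dimensional set.

\begin{lemma}\label{lem:fold}
There is a compact set $Z\subset[-2r,1+2r]^d\times[0,2r]$, a finite union of smooth $2$-dimensional surfaces, with the following property. For each $\delta>0$ there is a diffeomorphism $\theta$, supported in the $Cr$-neighborhood of $I\times\{0\}$ and moving points by at most $Cr$, that maps $I\times\{0\}$ into the $\delta$-neighborhood of $Y\cup Z$.
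\end{lemma}

\begin{proof}
We may assume that $\delta<r/4$. Prolong $\gamma_v$ straight backwards through $v$ by a length $2r$, and straight forwards by $2\sigma$, to an arc $\tilde\gamma_v$. For small $\rho$, the nearest point projection $\pi$ onto $\tilde\gamma_v$ is smooth near $A_v$. By the disk theorem \cite[Section 8.3]{Hi}, there is a diffeomorphism $\psi$ of $\R^d$, supported in $B(v,r)$, such that $c_v'=\psi^{-1}(c_v)$ is a union of disjoint round balls centered on $\tilde\gamma_v$. Put $\ell_v=\psi(\tilde\gamma_v)$ and
\[
Z=\bigcup_v(\ell_v\cap A_v)\times[0,2r].
\]

Let $\chi\geq0$ be smooth, zero on $c_v'$, positive on $A_v\setminus c_v'$, and supported in the $\sigma$-neighborhood of $A_v$. The flow of the field $\chi(y)(\pi(y)-y)$ fixes $c_v'$ pointwise and maps $A_v$ into itself. After a long time it carries $A_v$ into any given neighborhood of $c_v'\cup(\tilde\gamma_v\cap A_v)$.

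Conjugate this flow by $\psi$, do the same for all $v$, and rescale time. Write $A=\bigcup A_v$, $c_*=\bigcup c_v$ and $\ell=\bigcup(\ell_v\cap A_v)$. We obtain a smooth isotopy $\kappa_\tau$, $0\leq\tau\leq1$, of $\R^d$ with $\kappa_0=\mathrm{id}$ such that:
\begin{itemize}
\item $\kappa_\tau$ fixes $c_*$ pointwise, and $\kappa_\tau(A)\subset A$;
\item $\kappa_1(A)$ lies in the $\delta/4$-neighborhood of $c_*\cup\ell$;
\item $\kappa_\tau$ preserves each $B(v,2r)$ or moves its points by at most $4r$ within $Q$, and it moves all other points by at most $2\sigma$.
\end{itemize}
Choose a neighborhood $A^+$ of $A$ such that $\kappa_\tau(A^+)$ lies in the $\delta/4$-neighborhood of $\kappa_\tau(A)$ for all $\tau$. Take smooth functions as follows:
\begin{itemize}
\item $\beta\colon\R^d\to[0,3r]$ equals $3r$ on $A$ and is supported in $A^+$;
\item $\zeta\colon\R\to[0,1]$ is supported in $(-7r,7r)$, with $\zeta(0)=1$ and $|\zeta'|<1/(3r)$;
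\item $\tau\colon\R\to[0,1]$ equals $1$ on $[0,2r-\delta/2]$ and vanishes outside $(-r,2r)$.
\end{itemize}
Let $\theta$ be the map $(y,t)\mapsto(y,t+\beta(y)\zeta(t))$, followed by the map $(y,t)\mapsto(\kappa_{\tau(t)}(y),t)$. It is a diffeomorphism with the stated support and displacement.

Consider $\theta(y,0)=(y',t)$, where $t=\beta(y)$. If $t<3r$, then $y\notin A$, and hence $y'\notin c_*$. If $t>0$, then $y\in A^+$. This gives four cases.
\begin{itemize}
\item If $t=0$, then $(y',t)\in\partial P$.
\item If $0<t\leq2r-\delta/2$, then $y'$ is within $\delta/2$ of $\partial c_*\cup\ell$.
\item If $2r-\delta/2<t<2r$, then $y'$ is within $\delta/4$ of $A\setminus\inter c_*$, and we have $(A\setminus\inter c_*)\times\{2r\}\subset\partial P$.
\item If $t\geq2r$, then $y'=y$ is within $\delta/4$ of $A$, and it lies outside $A$ unless $t=3r$.
\end{itemize}
In each case $(y',t)$ is within $\delta$ of $\partial P\cup Z$. For $y\in I$ we have $\dist(y',I)\leq2\sigma$, so we may replace $\partial P$ by $Y$.
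\end{proof}

Put $Q^+=Q\times[5r,6r]$ and $Q^-=Q\times[-2r,-r]$, and let $u_{Q^\pm}$ be the mean of $u$ over $Q^\pm$. We measure the jump of $u$ across $\Delta$ by
\[
\mathcal J(u)=\sum_Q|Q|\,|u_{Q^+}-u_{Q^-}|,
\]
where the sum runs over the cubes $Q$ of all the charts.

\begin{lemma}\label{lem:jump}
There is a constant $C_*$, independent of $r$, with the following property. For each small $r$ one can choose $\sigma$ and $s$ so that every normalized $K$-quasiconformal embedding $u$ of $\Sp^n\setminus Y(\sigma,s)$ satisfies $\mathcal J(u)\leq C_*r^{1-1/n}$.
\end{lemma}

\begin{proof}
The number $r$, the arcs $\gamma_v$ and the number $\rho$ are fixed throughout the proof. For $u$ as in the statement, let
\[
e_Q=\int_{(3Q\times(-3r,7r))\setminus Y}|Du|^n,
\]
where $3Q$ is the concentric cube of triple side. By \eqref{eq:bound}, $\sum_Qe_Q\leq C$. Let $z_v=(v,5r/2)$ be the center of the head.

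\smallskip
\textit{Step 1: the head stays near the lower side and does not degenerate.}
Consider the segments $\{y\}\times[-3r/2,5r/2]$ with $y\in\inter c_v$. They miss $Y$. Since $|c_v|\geq cr^d$, Fubini's theorem and H\"older's inequality show that one of them has an image of length at most $Ce_Q^{1/n}$. We apply Lemma \ref{lem:osc} along chains of boundedly many balls in $O_v$ and in $\{t<0\}$, and obtain
\begin{equation}\label{eq:lower}
|u(z_v)-u_{Q^-}|\leq Ce_Q^{1/n}.
\end{equation}

The family of these segments has modulus at least $c$, so the same is true of its image. The lower endpoints lie in the compact set $\br B(v,r/2)\times\{-3r/2\}$. This set is contained in the domain $\Sp^n\setminus(I'\times[0,3r])$, which misses $Y$ and $O_v$ and does not depend on $\sigma$ or $s$. By Theorem \ref{thm:compact}, the images of the lower endpoints have distance at least $c(r)$ from $u(O_v)$. The curves that cross a ring of large ratio have small modulus, and therefore
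\begin{equation}\label{eq:fat}
\diam u\bigl(\br B(v,r/2)\times\{5r/2\}\bigr)\geq c(r)>0,
\end{equation}
uniformly in $\sigma$, $s$ and $u$.

\smallskip
\textit{Step 2: a closed surface around the head and the tether.}
By Fubini's theorem there is a height $t_v\in(r/2,3r/2)$ such that $u(\cdot,t_v)$ belongs to $W^{1,n}(B(v,3r)\setminus c_v)$ and has $n$-energy at most $e_Q/r$ there. Lemma \ref{lem:holes} extends this function to a function $G$ on $B(v,3r)$ with
\begin{equation}\label{eq:holder}
|G(y)-G(y')|\leq C\bigl(e_Q\,|y-y'|/r\bigr)^{1/n}.
\end{equation}
Let $R=A_v'\times[t_v,4r]$. Its boundary meets $Y$ only within $c_v\times\{t_v\}$. Define a continuous map $\Phi\colon\partial R\to\R^n$ by setting $\Phi=G$ on $c_v\times\{t_v\}$ and $\Phi=u$ elsewhere. By \eqref{eq:holder},
\begin{equation}\label{eq:patch}
\begin{gathered}
\text{each point of }G(c_v)\text{ is within }C(s/r)^{1/n}\text{ of a point }u(y,t_v)\\
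\text{with }y\in B(v,r/2)\setminus c_v.
\end{gathered}
\end{equation}

\smallskip
\textit{Step 3: the head is trapped.}
We claim that for each $\sigma$ there is $s(\sigma)>0$ with the following property. If $s\leq s(\sigma)$, then for every $u$ and $v$ the winding number of $\Phi$ about $u(z_v)$ is $\pm1$.

Let $U_\sigma$ be the complement of $Y\cup\bigcup_v\br B(v,r/2)\times[0,2r]$. This set does not depend on $s$, and it is connected because the tethers reach beyond $I'$. Let $\alpha\subset U_\sigma$ be an arc that runs from $z_v$ along $\gamma_v\times\{5r/2\}$, rises vertically over $p_v$ to height $5r$, and then goes to $\infty$ while avoiding $A_v'\times[0,4r]$. It meets $\partial R$ only at the point $x_v=(p_v,4r)$.

By Theorem \ref{thm:compact}, the chordal distance from $u(\alpha)$ to the complement of $u(U_\sigma)$ has a positive lower bound that does not depend on $s$ or $u$. The points $u(y,t_v)$ in \eqref{eq:patch} lie in this complement, since $u$ is injective. Hence $u(\alpha)$ misses $G(c_v)$ when $s$ is small. Using injectivity again, we see that $x_v$ is the only point of $\partial R$ that $\Phi$ maps into $u(\alpha)$.

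Thus the winding number of $\Phi$ about $u(x)$ is constant on each of the two components of $\alpha\setminus\{x_v\}$, and it is zero on the unbounded one. To compare the two values, take a small box $O\subset R$ in the domain of $u$ whose top face lies in $\partial R$ and is centered at $x_v$. As a cycle, $\Phi$ is the sum of $u|_{\partial O}$ and a cycle defined on $\partial(R\setminus O)$. Near $x_v$ the arc $u(\alpha)$ misses the second cycle. The winding number of $u|_{\partial O}$ is $\pm1$ on $u(\inter O)$ and $0$ off $u(O)$. The two values therefore differ by $\pm1$, which proves the claim.

\smallskip
\textit{Step 4: the head is not in the tunnel around the tether.}
Take $\sigma_i\to0$ and $s_i\to0$ with $s_i\leq s(\sigma_i)$, and let $u_i$ be any corresponding embeddings. It suffices to show that
\begin{equation}\label{eq:liminf}
\liminf_{i\to\infty}\mathcal J(u_i)\leq Cr^{1-1/n}.
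\end{equation}
Indeed, if the lemma failed for some $r$ with $C_*=C+1$, we could choose the $u_i$ so as to violate \eqref{eq:liminf}.

Let $\Omega$ be the complement of $(I'\times\{0\})\cup\bigcup_v\br B(v,r)\times[0,3r]$, and let $\Omega_0=\Omega\setminus\bigcup_v\gamma_v\times[2r,3r]$. Both sets are connected. After passing to a subsequence, we may assume the following.
\begin{itemize}
\item The energies $e_Q$ of $u_i$ converge to numbers $\bar e_Q$, with $\sum_Q\bar e_Q\leq C$.
\item The maps $u_i$ converge locally uniformly in $\Omega_0$ to a $K$-quasiconformal embedding $F$. Since $n\geq4$, Lemma \ref{lem:ext} extends $F$ to such an embedding of $\Omega$.
\item The maps $u_i$ converge locally uniformly in each $O_v$. By \eqref{eq:fat}, the limit is an embedding.
\item The heights $t_v$ converge, and by \eqref{eq:holder} the functions $G$ converge uniformly.
\end{itemize}
Fix $v$, and identify the prisms $R$ with the limit prism by vertical affine maps. The maps $\Phi_i$ from Step 2 then converge uniformly on $\partial R$ to a map $\Phi$. It equals $F$ outside the disk $\br B(v,r)\times\{t_v\}$.

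Let $w=\lim u_i(z_v)$. A fixed ball about $w$ lies in $u_i(O_v)$ for all large $i$. This ball misses $F(\Omega_0)$, and hence, by continuity, it misses $F(\Omega)$. By \eqref{eq:patch} and injectivity, $\Phi_i(\partial R)$ stays a fixed distance from $w$ for large $i$. So Step 3 shows that $\Phi$ has winding number $\pm1$ about $w$.

Write $R=R_0\cup R_1$, where $R_0=\br B(v,2r)\times[t_v,4r]$ and $R_1=\br{R\setminus R_0}$. We have $R_1\subset\Omega$, so we may extend $\Phi$ over $R_1$ by $F$, and this extension omits $w$. Thus $\Phi|_{\partial R_1}$ has winding number $0$ about $w$, and $\Phi|_{\partial R_0}$ has winding number $\pm1$. In particular, $w$ lies in the convex hull of $\Phi(\partial R_0)$.

By \eqref{eq:holder}, the oscillation of $\Phi$ on the bottom of $R_0$ is at most $C\bar e_Q^{1/n}$. The rest of $\partial R_0$, together with $Q\times[4r,6r]$, is a connected set. It can be covered by boundedly many balls of radius $r/8$ whose doubles lie in $\Omega\cap(3Q\times(0,7r))$. By Lemma \ref{lem:osc} and the lower semicontinuity of the energy, the oscillation of $F$ on this set is also at most $C\bar e_Q^{1/n}$. Therefore $|w-F_{Q^+}|\leq C\bar e_Q^{1/n}$. Combining this with \eqref{eq:lower} gives
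\[
\lim_{i\to\infty}|(u_i)_{Q^+}-(u_i)_{Q^-}|\leq C\bar e_Q^{1/n}.
\]
There are at most $Cr^{-d}$ cubes. H\"older's inequality now yields
\[
\lim_{i\to\infty}\mathcal J(u_i)\leq Cr^d\sum_Q\bar e_Q^{1/n}\leq Cr^{d}\,r^{-d(1-1/n)}=Cr^{1-1/n},
\]
which is \eqref{eq:liminf}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lock}]
For each small $r$, choose $\sigma$ and $s$ by Lemma \ref{lem:jump}, and then $Z$ by Lemma \ref{lem:fold}. We claim that for small $\delta$, every normalized homeomorphism $f$ that is $K$-quasiconformal outside a compact subset of the $\delta$-neighborhood of $Y\cup Z$ satisfies
\begin{equation}\label{eq:J}
\mathcal J(f)\leq(C_*+1)r^{1-1/n}.
\end{equation}
Otherwise we let $\delta\to0$ along a sequence of counterexamples. A subsequence converges to a normalized $K$-quasiconformal embedding of the domain $\Sp^n\setminus(Y\cup Z)$. Since $n\geq4$, Lemma \ref{lem:ext} extends this embedding to $\Sp^n\setminus Y$. The convergence is uniform on each $Q^\pm$, so the limit contradicts Lemma \ref{lem:jump}.

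Fix such a $\delta<r/4$. Let $N_r$ be the open $\delta$-neighborhood of $Y\cup Z$, and let $\theta_r$ be given by Lemma \ref{lem:fold}. Then $\theta_r(\Delta)\subset N_r$. For small $r$, the map $\theta_r$ has the required support and displacement, and $|N_r|<\varepsilon$. It remains to show that $N_r$ is $(K,\varepsilon)$-negligible when $r$ is small.

Let $r_k\to0$, and let $f_k$ be normalized homeomorphisms that are $K$-quasiconformal outside compact subsets of $N_{r_k}$. A subsequence converges locally uniformly in $\Sp^n\setminus\Delta$ to a normalized $K$-quasiconformal embedding $F$. By \eqref{eq:bound}, it also converges in $L^1(B_4)$. So it suffices to prove that $F$ extends to a $K$-quasiconformal homeomorphism of $\Sp^n$.

Fix a small $a>0$, and let $k$ be so large that $6r_k<a$. We integrate along vertical segments from the levels $\pm a$ to the boxes $Q^\pm$, and use the Poincar\'e inequality in these boxes. Together with \eqref{eq:bound}, this gives
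\[
\int_I|f_k(y,a)-f_k(y,-a)|\,dy\leq\mathcal J(f_k)+C\int_{(I\times(-a,a))\setminus N_{r_k}}|Df_k|\leq\mathcal J(f_k)+Ca^{1-1/n}.
\]
By \eqref{eq:J}, it follows that $\int_I|F(y,a)-F(y,-a)|\,dy\leq Ca^{1-1/n}$. The map $F$ is in $W^{1,n}$ on each side of $\{t=0\}$. Letting $a\to0$, we see that its two traces agree almost everywhere on $I$. They agree off $I$ by continuity. Hence $F$ is in $W^{1,n}$ in a neighborhood of $\Delta$, and Lemma \ref{lem:ext} provides the extension.
\end{proof}

\section{Analytic facts}\label{sec:facts}

The first four statements are standard, and we record them in the form used above. We have also used the inequality $\operatorname{Mod}\Gamma\leq K\operatorname{Mod}u(\Gamma)$ for $K$-quasiconformal maps \cite[Sections 32--34]{Va}.

\begin{theorem}[Compactness, {\cite[Sections 19--21, 37]{Va}}]\label{thm:compact}
Let $\Omega\subset\Sp^n$ be a domain. Let $u_k$ be $K$-quasiconformal embeddings such that each compact subset of $\Omega$ lies in the domain of $u_k$ for large $k$.
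\begin{enumerate}[\upshape(1)]
\item If the $u_k$ fix three given points of $\Omega$, then a subsequence converges locally uniformly to a $K$-quasiconformal embedding.
\item If the $u_k$ are uniformly bounded in $\R^n$, then a subsequence converges locally uniformly to such an embedding or to a constant.
\item If the limit $u$ is an embedding, then each compact subset of $u(\Omega)$ lies in the image of $\Omega$ under $u_k$ for large $k$.
\end{enumerate}
Consequently, for compact $A\subset\Omega$, the chordal distance from $u(A)$ to $\Sp^n\setminus u(\Omega)$ has a positive lower bound over all $K$-quasiconformal embeddings $u$ of $\Omega$ that fix three given points.
\end{theorem}

\begin{lemma}[Extension]\label{lem:ext}
Let $V\subset\Sp^n$ be a domain, and let $Z\subset V\cap B_3$ be relatively closed in $V$ and of measure zero. Let $u$ be a $K$-quasiconformal embedding of $V\setminus Z$ that is bounded on $B_4\cap V\setminus Z$. Suppose that $u\in W^{1,n}(V\cap B_4)$, or that $\mathcal H^{n-1}(Z)=0$. Then $u$ extends to a $K$-quasiconformal embedding of $V$.
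\end{lemma}

\begin{proof}
Boundedness and injectivity give $u\in W^{1,n}(V\cap B_4\setminus Z)$. If $\mathcal H^{n-1}(Z)=0$, then almost every line parallel to a coordinate axis misses $Z$, so the second hypothesis implies the first. Thus $u$ is a non-constant quasiregular map. By Reshetnyak's theorems \cite{Ri}, it has a continuous open representative that maps null sets to null sets.

If two points had the same image, then the images of disjoint neighborhoods of them would overlap in an open set. This open set would contain a point outside the null set $u(Z)$, contrary to the injectivity of $u$ off $Z$.
\end{proof}

\begin{lemma}[Oscillation, \cite{Ge}, \cite{Va}]\label{lem:osc}
If $B\subset\R^n$ is a ball and $u\in W^{1,n}(2B)$ is an embedding into $\R^n$, then $\diam u(B)\leq C(n)\|Du\|_{L^n(2B)}$.
\end{lemma}

\begin{lemma}[Filling holes]\label{lem:holes}
Let $B\subset\R^{n-1}$ be a ball. Let $b_1,\dots,b_m$ be closed balls whose open doubles are pairwise disjoint and lie in $B$, and put $B'=B\setminus\bigcup b_i$. Every continuous $u\in W^{1,n}(B')$ has an extension $G$ to $B$ with
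\[
|G(y)-G(y')|\leq C(n)|y-y'|^{1/n}\|Du\|_{L^n(B')}.
\]
\end{lemma}

\begin{proof}
We use the usual extension for perforated domains \cite{CS}. Subtract from $u$ its mean over $2b_i\setminus b_i$, extend the difference into $b_i$ by inversion and a cutoff, and add the mean back. By the Poincar\'e inequality and scaling, the energy in $b_i$ is at most $C(n)$ times the energy in $2b_i\setminus b_i$. Morrey's inequality in $B$ gives the estimate, since $1-(n-1)/n=1/n$.
\end{proof}

The last statement is an approximate form of the Nash--Kuiper theorem \cite{Na,Ku}. We need the perturbation to be realized by a diffeomorphism of $\R^n$, so we include a proof.

\begin{prop}[Corrugation]\label{prop:corr}
Let $g$ be a diffeomorphism of $\R^n$, let $L\subset\R^n$ be a smoothly embedded $(n-1)$-sphere, and let $K>1$ and $\varepsilon>0$. There is a diffeomorphism $g'$ with $|g'-g|<\varepsilon$ that equals $g$ outside the $\varepsilon$-neighborhood of $L$ and is $K$-quasiconformal near $L$.
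\end{prop}

\begin{proof}
Quadratic forms close to the Euclidean one are sums of squares of fixed linear forms $\ell_1,\dots,\ell_q$, with positive coefficients that depend smoothly on the form. Hence, for a large constant $\Lambda$, there are smooth functions $a_i$ on $L$ with
\[
\Lambda^2|\xi|^2-|Dg(x)\xi|^2=\sum_{i=1}^qa_i(x)^2\ell_i(\xi)^2,\qquad x\in L,\ \xi\in\R^n.
\]
Fix a large integer $m$. We modify $g$ in $qm$ steps, using each index $i$ exactly $m$ times.

Let $u$ be the restriction to $L$ of the current diffeomorphism, and assume that its induced metric is at least half of the metric induced by $g$. Put $a=a_i/\sqrt m$ and $\ell=\ell_i|_L$. Let $\nu$ be a unit normal field along $u$, and let $V$ be the tangent field along $u$ with $\langle V,du\rangle=d\ell$. The length $|V|$ is bounded in terms of $g$ and $\ell_i$ alone. For a large frequency $\omega$, set
\[
w=\omega^{-1}\Bigl(\sqrt2\,a\sin(\omega\ell)\,\nu-\tfrac14a^2\sin(2\omega\ell)\,V\Bigr).
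\]
Then
\[
dw=\bigl(\sqrt2\,a\cos(\omega\ell)\,\nu-\tfrac12a^2\cos(2\omega\ell)\,V\bigr)d\ell+O(\omega^{-1}).
\]
Since $2\cos^2x-\cos2x=1$, it follows that
\[
|d(u+w)|^2=|du|^2+a^2d\ell^2+O(m^{-2})+O(\omega^{-1}).
\]
The constant in $O(m^{-2})$ is the same at every step. The constant in $O(\omega^{-1})$ depends on the step, but $\omega$ is chosen last.

Extend $w\circ u^{-1}$ from $u(L)$ to a thin tubular neighborhood by the nearest point projection, and multiply it by a cutoff that does not depend on $\omega$. The resulting field $\tilde w$ satisfies $|\tilde w|=O(\omega^{-1})$ and $|D\tilde w|\leq O(m^{-1/2})+O(\omega^{-1})<1/2$. So $\mathrm{id}+\tilde w$ is a diffeomorphism, and we compose the current map with it. If $m$ is large and each $\omega$ is large, then the assumption on the induced metric holds at every step. After the last step we have a diffeomorphism $g_1$, within $\varepsilon/2$ of $g$ and equal to $g$ outside the $\varepsilon$-neighborhood of $L$, that induces on $L$ the metric $\Lambda^2|\xi|^2+O(1/m)$.

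It remains to correct the normal derivative. Let $\nu_L$ be a unit normal of $L$, and let $\nu$ be the unit normal of $g_1(L)$ on the corresponding side. Put $W=(Dg_1)^{-1}(\Lambda\nu)$, so that $\langle W,\nu_L\rangle=e^b$ for a smooth function $b$ on $L$. Let $W'=\frac{b}{e^b-1}(W-\nu_L)$, where the quotient is $1$ at $b=0$. Let $\tau$ be the signed distance to $L$, let $\pi$ be the nearest point projection onto $L$, and let $\chi$ be a cutoff equal to $1$ near $0$.

The time-one map $\kappa$ of the field $\tau\chi(\tau/\eta)\,W'\circ\pi$ fixes $L$ pointwise, and $D\kappa(\nu_L)=W$ along $L$. It is supported within $O(\eta)$ of $L$ and moves points by $O(\eta)$. Take $g'=g_1\circ\kappa$ with $\eta$ small. Along $L$, the differential $Dg'$ is within $O(1/m)$ of $\Lambda$ times a rotation. For large $m$ we therefore have $|Dg'|^n<KJ_{g'}$ on $L$, and hence near $L$.
\end{proof}

\end{document}
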